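\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dtv}{d_{TV}}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Po}{Po}
\DeclareMathOperator{\aut}{aut}

\title[Sprinkling for spread graphs]{Sprinkling for spread graphs and expectation thresholds in random regular graphs}
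\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random graph on $n$ vertices is $D$-spread if it contains any $s$ given edges with probability at most $(D/n)^s$. We prove that every relabelling-invariant $D$-spread random graph of maximum degree at most $d$ can be coupled inside the random $d$-regular graph, with probability close to one, provided that $D^2\ll d\le n^{1/10}$. Hence, for random regular graphs of constant degree, the fractional Kahn--Kalai theorem holds without its logarithm.
The method has three further consequences.
First, sprinkling for random regular graphs extends to every invariant spread model of regular graphs of bounded degree.
Second, a random regular graph of large constant degree contains, simultaneously, all bounded-degree spanning graphs of expectation threshold $O(1/n)$, except those which have more short cycles than it does.
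Third, every increasing graph property with fractional expectation threshold $o(\sqrt{\log n}/n)$ has threshold at most $(1+o(1))\log n/n$ in the binomial random graph, and this constant is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about random regular graphs comes from comparing them with models that are easier to analyse. When the degree is much larger than $\log n$, one can use the binomial random graph $G(n,p)$, thanks to the sandwich conjecture of Kim and Vu \cite{KV}, whose proof was completed by Behague, Il'kovi\v{c} and Montgomery \cite{BIM}. For degrees below $\log n$, the binomial random graph has isolated vertices and gives no information on spanning subgraphs. In that range one plants the desired structure, completes it at random to a regular graph, and tries to show that the outcome resembles the uniform model. \\

Let $G(n,d)$ be the uniform random $d$-regular graph on $[n]$, where $dn$ is always even, and let $\mu_d$ be its law. Given two laws $\alpha,\beta$ on graphs, $\alpha\oplus\beta$ is the law of the union of two independent samples conditioned to share no edge. We say that $\alpha$ is \emph{contiguous with respect to} $\beta$ if events of probability $o(1)$ under $\beta$ have probability $o(1)$ under $\alpha$. Planting is known to succeed in a number of cases, including the following:
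\begin{itemize}
\setlength\itemsep{0.3em}
\item for fixed $d\ge3$, when one plants Hamilton cycles, perfect matchings or uniform regular graphs \cite{RW,Jan95,MRRW,KW} (see \cite{Wor} for a survey, and \cite{FP} for hypergraphs);
\item for several ranges of growing degrees, in which $\dtv(\mu_r\oplus\mu_{d-r},\mu_d)=o(1)$; this is the sprinkling conjecture of Isaev, McKay, Southwell and Zhukovskii \cite{IMSZ}, and Portier \cite{Por}, building on \cite{Gao,HLMPW}, proved it for even $n$ and $\omega(1)=d\le n^{1/10}$.
\end{itemize}
The arguments for sparse graphs rest on second moment calculations that are specific to the planted structure. \\

For $G(n,p)$ there is a general theorem which avoids such calculations. Let $D\ge1$. We call a random graph $H$ on $[n]$ \emph{$D$-spread} if
\[
 \PP(F\subseteq H)\le (D/n)^{e(F)}\qquad\text{for every graph $F$ on $[n]$},
\]
and \emph{invariant} if its law is preserved by all relabellings of the vertices. Frankston, Kahn, Narayanan and Park \cite{FKNP} proved that if an increasing family $\cF$ supports a $D$-spread random graph, then its threshold in $G(n,p)$ is $O(D\log n/n)$. This is Talagrand's fractional form \cite{Tal} of the Kahn--Kalai conjecture \cite{KK}, which was later settled by Park and Pham \cite{PP}. In the standard examples with $D=O(1)$, the logarithm is caused by vertices of small degree. Regular graphs have no such vertices, which suggests the following question.

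\begin{question}\label{q:main}
If a graph property supports an $O(1)$-spread random graph of bounded degree, does it hold in a random regular graph of constant degree?
\end{question}

Our first result gives a positive answer, in the form of a coupling. In the statements below, $C$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:coupling}
Let $d\le n^{1/10}$, and let $H$ be an invariant $D$-spread random graph of maximum degree at most $d$. Then there is a coupling of $H$ and $G\sim\mu_d$ such that
\[
 \PP(H\subseteq G)\ge 1-\frac{CD}{\sqrt d}-o(1).
\]
\end{theorem}

A graph property is closed under isomorphism, so a spread random graph supported on it can be made invariant by a random relabelling. Conversely, for fixed $d$, conditioning $G(n,d)$ on an event of probability bounded away from zero gives an $O(1)$-spread random graph. Thus the hypothesis of Question~\ref{q:main} characterises the increasing graph properties that hold, with probability at least $1/2$, at some constant degree. Invariance is needed. A uniform perfect matching across a fixed bisection is $O(1)$-spread, but for fixed $d$, with high probability some vertex of $G(n,d)$ has no neighbour on the other side. \\

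Our second result says that the first layer in a sprinkling argument does not have to be uniform. It may be, for instance, a randomly relabelled random bipartite regular graph, or a random copy of any prescribed $2$-factor of girth $\Omega(\log n)$.

\begin{theorem}\label{thm:sprinkling}
Fix $r,D\ge1$, and let $\alpha$ be the law of an invariant $D$-spread random $r$-regular graph on $[n]$.
\begin{enumerate}
\item[(a)] For every fixed $d\ge CD^2$, the law $\alpha\oplus\mu_{d-r}$ is contiguous with respect to $\mu_d$. If the short cycle counts under $\alpha$ converge jointly to independent Poisson variables, possibly of mean zero, then the two laws are mutually contiguous.
\item[(b)] If $n$ is even and $\omega(1)=d\le n^{1/10}$, then $\dtv(\alpha\oplus\mu_{d-r},\mu_d)=o(1)$.
\end{enumerate}
\end{theorem}

Part (b) is deduced from part (a) with the results of \cite{Por}. Since $C$ is large, part (a) does not recover the classical theorems for small $d$. \\

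\textbf{Universality.}
Call a fixed graph on $[n]$ \emph{$D$-spread} if a uniformly random relabelling of it is $D$-spread, and let $\cH(n,D,d)$ be the class of such graphs with maximum degree at most $d$. For bounded degrees, this is just a first moment condition. If $H$ has maximum degree $\Delta$, and each subgraph of $H$ has at least one copy in expectation in $G(n,D/n)$, then $H$ is $110\Delta D$-spread (see Lemma~\ref{lem:examples}). The theorem of \cite{FKNP} embeds one graph at a time, whereas our method embeds the whole class at once. Let $c_k(H)$ denote the number of cycles of length $k$ in $H$.

\begin{theorem}\label{thm:universal}
Let $G\sim\mu_d$.
\begin{enumerate}
\item[(a)] If $d\le n^{1/10}$, then with probability at least $1-CD^3/d-o(1)$, the graph $G$ contains a copy of every member of $\cH(n,D,d)$.
\item[(b)] Fix $D$ and $d\ge CD^3$, and let $g=g(n)\to\infty$. With high probability, $G$ contains a copy of every $H\in\cH(n,D,d)$ such that $c_k(H)\le c_k(G)$ for all $3\le k\le g$.
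\end{enumerate}
\end{theorem}

The condition on cycles is clearly necessary, so part (b) determines exactly which members of $\cH(n,D,d)$ are subgraphs of $G$. \\

\textbf{The binomial random graph.}
The same method shows that, in the presence of symmetry, the logarithm of \cite{FKNP} can be replaced by an additive term with the optimal constant.

\begin{theorem}\label{thm:binomial}
For every $\eps\in(0,1)$ there is $C_\eps$ such that the following hold for all sufficiently large $n$, all $D\ge1$ and all $p\le1$.
\begin{enumerate}
\item[(a)] If $np\ge(1+\eps)\log n+C_\eps D^2$, then every invariant $D$-spread random graph $H$ can be coupled with $G\sim G(n,p)$ so that $\PP(H\subseteq G)\ge1-\eps$.
\item[(b)] If $np\ge(1+\eps)\log n+C_\eps D^3$, then with probability at least $1-\eps$, the graph $G(n,p)$ contains a copy of every $D$-spread graph on $n$ vertices.
\end{enumerate}
\end{theorem}

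An increasing family $\cF$ with fractional expectation threshold $q_f$ supports a $D$-spread random graph with $D=\max\{1,2nq_f\}$ (see \cite{Tal,FKNP}). So the threshold of every increasing graph property satisfies
\[
 p_c(\cF)\le(1+\eps)\frac{\log n}{n}+O_\eps\bigl(nq_f^2\bigr).
\]
This is of smaller order than the bound $O(q_f\log n)$ of \cite{FKNP} whenever $1\ll nq_f\ll\log n$. If $nq_f=o(\sqrt{\log n})$ and the property excludes isolated vertices, then it has a sharp threshold at $\log n/n$. The logarithm has been removed before under stronger spread assumptions, for instance for the square of a Hamilton cycle \cite{KNP}, but such results concern denser structures. Here is a concrete case of our theorems.

\begin{corollary}\label{cor:planar}
For all $\Delta\ge1$ and $c>0$ there is $d_0$ such that, for every fixed $d\ge d_0$ and $\eps>0$, each of $G(n,d)$ and $G(n,(1+\eps)\log n/n)$ contains with high probability every $n$-vertex planar graph of maximum degree at most $\Delta$ and girth at least $c\log n$.
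\end{corollary}

This class includes all spanning trees of maximum degree at most $\Delta$. For these, Montgomery \cite{Mon} proved universality of $G(n,p)$ at $p=C_\Delta\log n/n$, and the constant $1+\eps$ was obtained for individual trees from certain families in \cite{HKS,MonComb}. \\

\textbf{Future directions of research.}
We do not expect the powers of $D$ in our embedding results to be optimal. We ask whether the conclusion $\PP(H\subseteq G)=1-o(1)$ holds in Theorem~\ref{thm:coupling} as soon as $d\gg D\log(2D)$. A different approach would be needed, because the planted graph can be detected when $d$ is much smaller than $D^2$ (see the end of Section~\ref{sec:planting}). It would also be interesting to remove the uniform layer from Theorem~\ref{thm:sprinkling}, by proving that $\alpha\oplus\dots\oplus\alpha$ approaches the uniform model as the number of copies grows. For $\alpha=\mu_1$, this is the main theorem of \cite{Por}. \\

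\textbf{AI Declaration.}
This paper, including its proofs, was produced by an AI system. The arguments have not been checked by a human reader or by a proof assistant.

\section{Outline of proofs}

We work in the pairing model. Plant $H$, pair the remaining points uniformly, and let $L$ be the density of the resulting law with respect to the uniform pairing. We split $L$ into orthogonal components $L^{=k}$, according to the degree as a polynomial in the indicators of pairs. The main estimate is
\begin{equation}\label{eq:outline}
 \|L^{=k}\|^2\le (C_0D^2/d)^k\qquad\text{for every }k\ge1 .
\end{equation}
The use of orthogonal decompositions for spanning subgraph counts goes back to Janson \cite{Jan94}, and was adapted to regular graphs by Gao \cite{Gao}. Planted models were used to study spread measures by Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}.

In $G(n,d/n)$, each graph with $k$ edges would contribute at most $(D/n)^{2k}(n/d)^k$ to the left side of \eqref{eq:outline}. There are about $(n^2/k)^k$ such graphs, which is far too many. However, at most $(4n)^k$ of them have no vertex of degree one, and these give exactly the order in \eqref{eq:outline}. It is known that graphs with a leaf are redundant when counting small subgraphs of a regular graph (see, for example, \cite{SS}). Our task is to discard them for all $k$, up to order $dn$, at a cost that is only exponential in $k$.

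We do this in two steps. First, we bound $\|L^{=k}\|$ by the $\ell^2$ norm of the $k$-pair marginals of the planted law, and we show that one may first subtract from these marginals any function that ignores one of the $2k$ points. This step uses the regularity of the host. Second, by invariance, the marginals depend only on which of the $2k$ points share a vertex. An inclusion--exclusion over the ways of moving points to unused vertices then cancels every configuration with a leaf. Theorem~\ref{thm:coupling} follows once we know how to repair loops and double edges without deleting any adjacency, and we achieve this by threading all of them onto one cycle. \\

For universality, we observe that only $(O(D))^k$ isomorphism types of graphs with $k$ edges occur in $D$-spread graphs. So, as $H$ varies, the functions $L^{=k}$ stay in a space of dimension $(O(D))^k$. Taking a maximum over $H$ in \eqref{eq:outline} costs at most this dimension, which accounts for the third power of $D$. For fixed $d$, the components of bounded degree are, with high probability, functions of the short cycle counts. This leads to a version of the small subgraph conditioning method \cite{RW,Jan95} that is uniform in $H$. Finally, to prove Theorem~\ref{thm:binomial} we embed the pairing model in a random $2d$-out graph, and the latter in $G(n,p)$.

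\section{Planting a spread graph in the pairing model}\label{sec:planting}

Let $N=dn$ and $\Omega=[n]\times[d]$. The elements of $\Omega$ are \emph{points}, and $(v,i)$ lies at the vertex $v$. Let $\Gamma$ be the group of permutations of $\Omega$ that preserve its partition into vertices. A \emph{pairing} is a perfect matching of $\Omega$, and $Q$ is the uniform law on pairings. Norms and inner products of functions of the pairing are taken in $L^2(Q)$. A pairing $\pi$ projects to a $d$-regular multigraph on $[n]$. Deleting its loops and merging its parallel edges gives a simple graph $G(\pi)$.

Let $\cM_k$ be the set of matchings on $\Omega$ with $k$ pairs. For $S\in\cM_k$, let $V(S)$ be its set of points and let $\ind_S$ be the indicator of $S\subseteq\pi$. The mean of $\ind_S$ is
\[
 q_k=\prod_{i=0}^{k-1}\frac1{N-2i-1}\ge N^{-k}\qquad(0\le k\le N/2),
\]
and we set $q_k=0$ for $k>N/2$. Let $V_k$ be the span of $\{\ind_S:S\in\cM_k\}$. If $S\in\cM_{k-1}$ and $x\notin V(S)$, then
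\begin{equation}\label{eq:partner}
 \ind_S=\sum_{y\notin V(S)\cup\{x\}}\ind_{S\cup\{xy\}},
\end{equation}
so $V_{k-1}\subseteq V_k$ for $1\le k\le N/2$. Let $W_k$ be the orthogonal complement of $V_{k-1}$ in $V_k$, with $W_0=V_0$ and $W_k=\{0\}$ for $k>N/2$. We write $f^{=k}$ for the projection of $f$ to $W_k$, and $f^{\le k}=f^{=0}+\dots+f^{=k}$.

Let $H$ be an invariant random graph of maximum degree at most $d$. Independently at each vertex, assign the incident edges of $H$ to distinct points of that vertex, uniformly at random. This gives a matching $\widetilde H$ on $\Omega$. The \emph{planted pairing} is a uniformly random pairing containing $\widetilde H$. Its density with respect to $Q$ is the $\Gamma$-invariant function
\[
 L_H=\EE\bigl[\ind_{\widetilde H}/q_{e(H)}\bigr],
\]
where the expectation is over $\widetilde H$. When $H$ is a fixed graph, these notions refer to a uniformly random relabelling of $H$. In that case $L_H(\pi)>0$ implies that $G(\pi)$ contains a copy of $H$.

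All of our results come from the following estimate, which holds for every $n$.

\begin{theorem}\label{thm:levels}
There is an absolute constant $C_0\ge2$ such that the following hold whenever $D\ge1$, $d\ge8D$ and $k\ge1$.
\begin{enumerate}
\item[(a)] If $H$ is an invariant $D$-spread random graph which always has maximum degree at most $d$ and at most $N/8$ edges, then $\|L_H^{=k}\|^2\le(C_0D^2/d)^k$.
\item[(b)] We have $\bigl\|\max_{H\in\cH(n,D,d)}|L_H^{=k}|\bigr\|^2\le(C_0D^3/d)^k$.
\end{enumerate}
\end{theorem}

Let $\Omega_k$ be the set of sequences $x=(x_1,\dots,x_{2k})$ of distinct points, and for $x\in\Omega_k$ let $S(x)=\{x_1x_2,\dots,x_{2k-1}x_{2k}\}$. A function on $\Omega_k$ is \emph{degenerate} if it is a sum of functions, each of which depends on at most $2k-1$ coordinates. Our first lemma recovers $L^{=k}$ from the marginals. It uses harmonic polynomials on perfect matchings, which were studied by Filmus and Lindzey \cite{FL}; we prove everything that we need.

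\begin{lemma}\label{lem:harmonic}
For $1\le k\le N/2$ there is a linear map $\Pi_k:\mathbb R^{\Omega_k}\to W_k$ with the following properties.
\begin{enumerate}
\item[(i)] If $p(x)=\langle L,\ind_{S(x)}\rangle$ for some function $L$, then $\Pi_kp=L^{=k}$.
\item[(ii)] If $u$ is degenerate, then $\Pi_ku=0$.
\item[(iii)] For every $u$, we have $\|\Pi_ku\|^2\le\frac{N^k}{2^kk!}\sum_{x\in\Omega_k}u(x)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $c:\cM_k\to\mathbb R$ \emph{harmonic} if $\sum_{y}c(S\cup\{xy\})=0$ for all $S\in\cM_{k-1}$ and $x\notin V(S)$, where $y$ ranges as in \eqref{eq:partner}. Let $Uc=\sum_{S\in\cM_k}c(S)\ind_S$. We claim that $U$ is a bijection from the harmonic functions to $W_k$, and that for harmonic $c$,
\begin{equation}\label{eq:frame}
 \|Uc\|^2\ge q_k\sum_{S\in\cM_k}c(S)^2 .
\end{equation}

Let $c$ be harmonic. For $I\in\cM_{k-j}$ and a set $A$ of $2j$ points outside $V(I)$, let $\phi_I(A)$ be the sum of $c(I\cup T)$ over the perfect matchings $T$ of $A$. If $B$ is a set of $2j-1$ points outside $V(I)$, then $\sum_{A\supset B}\phi_I(A)=0$. To see this, group the terms according to the pairs of $T$ inside $B$, and apply harmonicity at the one remaining point of $B$. By summing over supersets, the same identity holds for every $B$ with $|B|<2j$. So, for any set $Y$ of points outside $V(I)$, inclusion--exclusion gives
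\begin{equation}\label{eq:complement}
 \sum_{A\cap Y=\emptyset}\phi_I(A)=\sum_{B\subseteq Y}(-1)^{|B|}\sum_{A\supseteq B}\phi_I(A)=\sum_{A\subseteq Y}\phi_I(A).
\end{equation}
Now let $R\in\cM_t$ with $t\in\{k-1,k\}$. If $\ind_S\ind_R$ is not identically zero, then $S$ consists of a subset $I$ of $R$ and of $j=k-|I|$ pairs outside $V(R)$, and the mean of this product is $q_{t+j}$. By \eqref{eq:complement} with $Y=V(R\setminus I)$,
\[
 \langle Uc,\ind_R\rangle=\sum_{I\subseteq R}q_{t+j}\sum_{A\subseteq V(R\setminus I)}\phi_I(A).
\]
If $t=k-1$, then $|V(R\setminus I)|=2j-2$ and the inner sum is empty. Hence $Uc\in W_k$. If $t=k$, then the inner sum is $\phi_I(V(R\setminus I))$. Multiplying by $c(R)$ and summing over $R$, we obtain
\[
 \|Uc\|^2=\sum_{j=0}^kq_{k+j}\sum_{I\in\cM_{k-j}}\sum_A\phi_I(A)^2 .
\]
The term $j=0$ gives \eqref{eq:frame}, and in particular $U$ is injective on harmonic functions. For surjectivity, suppose that $g\in W_k$ is orthogonal to $Uc$ for every harmonic $c$. By \eqref{eq:partner}, the function $c(S)=\langle g,\ind_S\rangle$ is harmonic, so $0=\langle g,Uc\rangle=\sum_Sc(S)^2$. Thus $g$ is orthogonal to $V_k$, and $g=0$. This proves the claim.

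We may therefore define $\Pi_ku$ as the unique element of $W_k$ such that, for every harmonic $c$,
\[
 \langle\Pi_ku,Uc\rangle=\frac1{2^kk!}\sum_{x\in\Omega_k}u(x)\,c(S(x)).
\]
Every $S\in\cM_k$ equals $S(x)$ for $2^kk!$ sequences $x$, which gives (i). The sum of $c(S(x))$ over any one coordinate vanishes, which gives (ii). Finally, choose $c$ with $Uc=\Pi_ku$. By Cauchy--Schwarz and \eqref{eq:frame},
\[
 \|\Pi_ku\|^4\le\Bigl(\frac1{2^kk!}\sum_xu(x)^2\Bigr)\sum_Sc(S)^2\le\Bigl(\frac1{2^kk!}\sum_xu(x)^2\Bigr)\frac{\|\Pi_ku\|^2}{q_k},
\]
and (iii) follows from $q_k\ge N^{-k}$.
\end{proof}

Call a sequence of vertices \emph{leafless} if no vertex appears in it exactly once, and call $x\in\Omega_k$ leafless if its sequence of vertices is. A leafless sequence of length $2k$ takes at most $k$ values. So there are at most $\binom nkk^{2k}$ of them if $k\le n$, and at most $n^{2k}$ otherwise. In both cases,
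\begin{equation}\label{eq:leafless}
 \text{the number of leafless sequences in $[n]^{2k}$ is at most }(\ee nk)^k .
\end{equation}
The next lemma is where the symmetry is used.

\begin{lemma}\label{lem:leaves}
Let $2k\le n$, and let $u:\Omega_k\to\mathbb R$ be $\Gamma$-invariant. There is a $\Gamma$-invariant function $\widetilde u$, supported on leafless sequences, such that $u-\widetilde u$ is degenerate and $\max|\widetilde u|\le4^k\max|u|$.
\end{lemma}

\begin{proof}
Let $\sigma(x)$ be the partition of $[2k]$ in which $i$ and $j$ share a block when $x_i$ and $x_j$ lie at the same vertex. Sequences with the same partition lie in the same orbit of $\Gamma$, so $u(x)=\psi(\sigma(x))$ for some function $\psi$. For $I\subseteq[2k]$, let $\sigma^I$ be obtained from $\sigma$ by moving every element of $I$ to a block of its own. As $2k\le n$, the partition $\sigma(x)^I$ also arises from some sequence in $\Omega_k$. Set
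\[
 \widetilde u(x)=\sum_{I\subseteq[2k]}(-1)^{|I|}\psi\bigl(\sigma(x)^I\bigr).
\]
The term $I=\emptyset$ is $u(x)$, and a term with $i\in I$ does not depend on $x_i$. So $u-\widetilde u$ is degenerate. If $\{i\}$ is a block of $\sigma(x)$, then the terms $I$ and $I\cup\{i\}$ cancel for every $I\not\ni i$, and $\widetilde u(x)=0$. The bound holds because there are $4^k$ terms.
\end{proof}

We can now prove the main estimate.

\begin{proof}[Proof of Theorem~\ref{thm:levels}]
We begin with (a). Since $L_H\in V_{\lfloor N/8\rfloor}$, we may assume that $k\le N/8$. Let $p(x)$ be the probability that the planted pairing contains $S(x)$. Let $\xi$ be the indicator of $V(\widetilde H)$, and put $w_j=q_{e(H)+j}/q_{e(H)}$. For $j\le k$ we have $w_j\le(2/N)^j$. A pair of the planted pairing either belongs to $\widetilde H$ or avoids $V(\widetilde H)$. Hence
\[
 p(x)=\sum_{T\subseteq[k]}\EE\Bigl[w_{k-|T|}\prod_{i\in T}\ind\{x_{2i-1}x_{2i}\in\widetilde H\}\prod_{i\notin T}\bigl(1-\xi(x_{2i-1})\bigr)\bigl(1-\xi(x_{2i})\bigr)\Bigr].
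\]
Given $T$, call the points $x_{2i-1},x_{2i}$ with $i\notin T$ \emph{loose}. When the last product is expanded, every term that omits the factor $\xi$ of some loose point is degenerate. The number of loose points is even, so $p$ differs by a degenerate function from
\begin{equation}\label{eq:uH}
 u_H(x)=\sum_{T\subseteq[k]}\EE\bigl[w_{k-|T|}\ind_{A(x,T)}\bigr],
\end{equation}
where $A(x,T)$ is the event that $\widetilde H$ contains the pairs indexed by $T$ and covers all loose points. By Lemma~\ref{lem:harmonic}, we have $L_H^{=k}=\Pi_ku_H$.

Next we bound $u_H$. Let $\beta=\ee^2D/(d^2n)$, and note that $N\beta\le1$. The falling factorial satisfies $(d)_f\ge(d/\ee)^f$ for $0\le f\le d$. So, if $S\in\cM_s$ has $f_v$ points at the vertex $v$, then
\[
 \PP(S\subseteq\widetilde H)\le(D/n)^s\prod_v\frac1{(d)_{f_v}}\le\beta^s .
\]
Let $j=k-|T|$. On $A(x,T)$, some $2i$ of the loose points are matched to each other by $\widetilde H$, and the other $2j-2i$ are matched to points outside $x$. A set of $2i$ points has at most $N^i$ perfect matchings. Thus
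\[
 \PP(A(x,T))\le\beta^{k-j}\sum_{i=0}^j\binom{2j}{2i}(N\beta)^i(N\beta)^{2j-2i}\le\beta^{k-j}(4N\beta)^j,
\]
and so $0\le u_H(x)\le\sum_j\binom kj8^j\beta^k=(9\beta)^k$.

If $2k\le n$, let $\widetilde u$ be obtained from $u_H$ by Lemma~\ref{lem:leaves}. If $2k>n$, let $\widetilde u=u_H$. In both cases $|\widetilde u|\le(36\beta)^k$, and the support of $\widetilde u$ has size at most $d^{2k}(\ee nk)^k$. This follows from \eqref{eq:leafless} in the first case, and from $n^{2k}\le(2nk)^k$ in the second. Using Lemma~\ref{lem:harmonic} and $k!\ge(k/\ee)^k$, we conclude that
\begin{equation}\label{eq:level-a}
 \|L_H^{=k}\|^2=\|\Pi_k\widetilde u\|^2\le\frac{N^k}{2^kk!}\,d^{2k}(\ee nk)^k(36\beta)^{2k}\le\Bigl(\frac{648\,\ee^6D^2}{d}\Bigr)^k .
\end{equation}

We turn to (b). Every $H\in\cH(n,D,d)$ has at most $\binom n2D/n\le N/8$ edges, so the argument above applies to it. Define the \emph{shape} of $(x,T)$ as the isomorphism type of the following object: the multigraph on the vertices met by $x$ whose edges are the pairs indexed by $T$, with each vertex decorated by its number of loose points. By invariance, the summand in \eqref{eq:uH} depends only on $H$ and on the shape. It vanishes unless the multigraph is isomorphic to a subgraph of $H$. Call a shape \emph{admissible} if its multigraph is isomorphic to a subgraph of some member of $\cH(n,D,d)$. Then every $u_H$ is a linear combination of the functions
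\[
 x\mapsto\bigl|\{T:(x,T)\text{ has shape }\tau\}\bigr|,\qquad\tau\text{ admissible}.
\]

To count admissible shapes, we first count their $2$-cores. By \eqref{eq:leafless}, the number of $s$-edge graphs on $[n]$ with no vertex of degree one is at most $(\ee ns)^s/(2^ss!)\le(4n)^s$. If an $s$-edge graph $F$ is isomorphic to a subgraph of a $D$-spread graph, then by the union bound $F$ has at least $(n/D)^s$ copies in $K_n$. So there are at most $(4D)^s$ isomorphism types of $2$-cores with $s$ edges, and at most $2(4D)^k$ in total.

Fix the $2$-core and an ordering of its vertices. The edges outside it form a forest, each tree of which contains at most one vertex of the core. Join a new root to the vertices of the core, in order, and then to one vertex of each remaining tree. Represent every loose point by a marked leaf attached to its vertex. The resulting marked plane tree has at most $4k$ edges, and together with the core it determines the shape. There are at most $\sum_{j\le4k}4^j2^j\le2\cdot8^{4k}$ such trees. So the number of admissible shapes is at most $(2^{16}D)^k$.

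As $\Pi_k$ is linear, the functions $L_H^{=k}$ all lie in one space of dimension $M\le(2^{16}D)^k$. If $f_1,\dots,f_M$ is an orthonormal basis of this space, then Cauchy--Schwarz gives
\[
 L_H^{=k}(\pi)^2\le\|L_H^{=k}\|^2\sum_{i=1}^Mf_i(\pi)^2\qquad\text{for all $H$ and $\pi$}.
\]
The last sum has mean $M$ and does not depend on $H$. Together with \eqref{eq:level-a}, this proves (b) with $C_0=2^{16}\cdot648\,\ee^6$.
\end{proof}

Summing over $k$ gives our embedding results in the pairing model.

\begin{corollary}\label{cor:pairing}
There is an absolute constant $C_1$ such that the following hold for $\pi\sim Q$.
\begin{enumerate}
\item[(a)] Every invariant $D$-spread random graph $H$ of maximum degree at most $d$ can be coupled with $\pi$ so that $\PP(H\not\subseteq G(\pi))\le C_1D/\sqrt d$.
\item[(b)] With probability at least $1-C_1D^3/d$, the graph $G(\pi)$ contains a copy of every member of $\cH(n,D,d)$.
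\end{enumerate}
\end{corollary}

\begin{proof}
For (a), we may assume that $d\ge4C_0D^2$. Replace $H$ by the empty graph whenever it has more than $N/8$ edges. This preserves both invariance and spread, and by Markov's inequality it happens with probability at most $4D/d$. By Theorem~\ref{thm:levels}(a), the total variation distance between the planted pairing and $Q$ is at most $\frac12\|L_H-1\|\le(C_0D^2/d)^{1/2}$. The planted pairing contains $H$, so (a) follows.

For (b), we may assume that $d\ge4C_0D^3$. By Theorem~\ref{thm:levels}(b) and the triangle inequality, $\|\max_H|L_H-1|\|\le2(C_0D^3/d)^{1/2}$. So the probability that some $L_H$ vanishes is at most $4C_0D^3/d$.
\end{proof}

The power $D^2$ in Theorem~\ref{thm:levels}(a) cannot be lowered. Fix $d$ and a large $D\le d/10$. Choose a random bisection, keep each crossing pair with probability $D/n$, and delete all edges at vertices of degree greater than $d$. Planting this $D$-spread graph produces, with high probability, a cut of size $dn/4+\Omega(Dn)$. By Azuma's inequality and a union bound, with high probability all cuts of the uniform pairing have size at most $dn/4+O(n\sqrt d)$. So the two laws are asymptotically singular when $D^2/d$ is large.

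\section{Sprinkling and universality for random regular graphs}\label{sec:regular}

We will use the following result of McKay \cite[Theorem 4.6]{McK}. Let $g_1,\dots,g_n\le g$ be non-negative integers with sum $2m$, let $X$ be a graph on $[n]$ of maximum degree at most $\Delta$, and suppose that $g(g+\Delta)=o(m)$. Then the number of graphs with degree sequence $(g_v)$ that share no edge with $X$ is
\begin{equation}\label{eq:mckay}
 \frac{(2m-1)!!}{\prod_vg_v!}\exp\Bigl(-\lambda-\lambda^2-\frac1{2m}\sum_{uv\in E(X)}g_ug_v+O\Bigl(\frac{g^2(g+\Delta)^2}{m}\Bigr)\Bigr),
\end{equation}
where $\lambda=\frac1{4m}\sum_vg_v(g_v-1)$.

A uniform pairing is simple with probability only about $\ee^{-d^2/4}$, so we cannot transfer Corollary~\ref{cor:pairing} to $G(n,d)$ by conditioning. We use the following coupling instead. For other couplings between the pairing model, $G(n,d)$ and $G(n,p)$, see \cite{GIP}.

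\begin{lemma}\label{lem:simple}
If $d\le n^{1/10}$, then there is a coupling of $\pi\sim Q$ and $G\sim\mu_d$ such that $\PP(G(\pi)\not\subseteq G)=O(1/d)+o(1)$.
\end{lemma}

\begin{proof}
We may assume that $d\ge10$. Let $a$ be the number of loops and $b$ the number of pairs of parallel edges, and put $\ell=a+2b$. Call $\pi$ \emph{clean} if these $a+b$ cycles are vertex-disjoint and no edge joins two of them. Otherwise there is a subgraph with $s\le5$ edges and $s-1$ vertices, which has probability $O(d^5/n)=o(1)$. We have $\EE a=(1+o(1))(d-1)/2$, $\EE[a(a-1)]\le(1+o(1))(\EE a)^2$ and $\EE\ell=O(d^2)$. By the inequalities of Chebyshev and Markov, with probability $1-O(1/d)-o(1)$ the pairing is clean and $3\le\ell\le d^3$.

Condition on $\pi$ being clean, with given values of $a$ and $b$ in this range. The multigraph is then uniform among the clean multigraphs with these parameters. In $G(\pi)$, the $\ell$ vertices on loops and double edges induce a matching $M$ of size $b$. Choose a uniformly random cycle $K$ on these $\ell$ vertices that contains $M$, and let $G'=G(\pi)\cup K$. Then $G'$ is simple and $d$-regular, and $K$ is an induced cycle of $G'$. Conversely, any $d$-regular graph $G'$, induced $\ell$-cycle $K$ of $G'$ and matching $M\subseteq K$ of size $b$ come from exactly one clean multigraph. So $(G',K,M)$ is uniform among such triples. It follows that $G'$ has density $Y/\EE Y$ with respect to $\mu_d$, where $Y$ is the number of induced $\ell$-cycles. It remains to show that $Y$ is concentrated under $\mu_d$.

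Let $F$ be a graph on $[n]$ with at most $2d^3$ edges and maximum degree at most $d$. Applying \eqref{eq:mckay} with $X=F$ and $g_v=d-d_F(v)$ gives
\[
 \mu_d(F\subseteq G)=(1+o(1))\,N^{-e(F)}\prod_v(d)_{d_F(v)}
\]
uniformly in $F$. Hence the expected number of $\ell$-cycles is $(1+o(1))\Lambda$, where $\Lambda=(d-1)^\ell/(2\ell)$. A given cycle, if present, has a chord with probability $O(\ell^2d/n)=o(1)$. So $\EE Y=(1+o(1))\Lambda$.

Now condition on the presence of a cycle $K$, and count the other $\ell$-cycles $K'$. Those edge-disjoint from $K$ contribute at most $(1+o(1))\Lambda$ in expectation. Suppose that the common edges form $j\ge1$ maximal paths, of lengths $s_1,\dots,s_j$ with sum $s<\ell$. There are at most $(2\ell)^j$ choices for these directed paths in $K$, at most $\ell^{j-1}$ choices for the lengths of the gaps between them in $K'$, and at most $n^{\ell-s-j}$ choices for the other vertices of $K'$. Each such $K'$ has conditional probability at most $(1+o(1))(d(d-1))^{\ell-s-j}d^{2j}N^{s-\ell}$. The total contribution is at most
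\[
 (1+o(1))\frac{(d-1)^\ell}{\ell}\sum_{j\ge1}\Bigl(\frac{4\ell^2}{n}\Bigr)^j\Bigl(\sum_{t\ge1}(d-1)^{-t}\Bigr)^j=o(\Lambda).
\]
Thus $\EE Y^2\le(1+o(1))(\Lambda^2+\Lambda)$. As $\Lambda\ge(d-1)^3/6$, the law of $G'$ is within $O(d^{-3/2})+o(1)$ of $\mu_d$ in total variation. Since $G(\pi)\subseteq G'$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:coupling} and~\ref{thm:universal}(a)]
Combine Corollary~\ref{cor:pairing} with Lemma~\ref{lem:simple}.
\end{proof}

In the next two lemmas, $d\ge4$ is fixed. Let $X_k$ be the number of $k$-cycles in the multigraph of a pairing, where $X_1$ counts loops and $X_2$ counts pairs of parallel edges. Under $Q$, these variables converge jointly to independent Poisson variables $Z_k$ of means $\lambda_k=(d-1)^k/(2k)$. Moreover, the pairing is simple with probability bounded away from zero, and conditioned on this its graph has law $\mu_d$ (see \cite{Wor}). We first extend the Poisson limit to planted pairings. We set $c_1(H)=c_2(H)=0$.

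\begin{lemma}\label{lem:poisson}
Fix a sequence $(b_k)$. Let $H$ be a graph on $[n]$ with maximum degree at most $d$, at most $N/8$ edges, and $c_k(H)\le b_k$ for all $k$. Let $\theta_k(H)$ be the mean of $X_k-c_k(H)$ in the planted pairing. Then, for each fixed $K$ and uniformly in $H$, we have $\theta_k(H)=\Theta(1)$ for $k\le K$, and $(X_k-c_k(H))_{k\le K}$ is within $o(1)$ in total variation of a vector of independent Poisson variables of means $\theta_k(H)$.
\end{lemma}

\begin{proof}
Fix $\widetilde H$. Call a pair \emph{new} if it is not in $\widetilde H$, and call a cycle new if it uses a new pair. Any bounded number $s$ of disjoint pairs of uncovered points appear together with probability $(1+o(1))(N-2e(H))^{-s}$. A new cycle with $s$ new pairs also contains $s$ paths of $H$, possibly trivial, so there are $O(n^s)$ candidates for it. Hence $\theta_k(H)=O(1)$. At least $n/2$ vertices have two uncovered points, and the cycles on these vertices that consist of new pairs give $\theta_k(H)=\Omega(1)$.

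Consider a joint factorial moment of the numbers of new cycles. Each vertex lies in only $O(n^{s-1})$ candidates with $s$ new pairs. So the tuples of vertex-disjoint cycles contribute the corresponding product of the $\theta_k(H)$, up to an error $o(1)$.

For any other tuple, the union of the cycles has a component $J$ that contains two distinct new cycles. Let $J$ have $s$ new pairs. Deleting them splits $J$ into connected pieces of $H$. Each piece meets a new cycle, so it contains at least two ends of new pairs, and there are at most $s$ pieces. If there were exactly $s$ pieces and all were trees, then $J$ would be unicyclic, which it is not. A tree can be placed in $H$ in $O(n)$ ways, and a piece containing a cycle in $O(1)$ ways. So $J$ has $O(n^{s-1})$ placements, while any component with $s'$ new pairs has $O(n^{s'})$. These tuples therefore contribute $O(1/n)$. The method of moments, applied along subsequences on which the $\theta_k(H)$ converge, completes the proof.
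\end{proof}

The following is our uniform version of small subgraph conditioning.

\begin{lemma}\label{lem:conditioning}
Fix a sequence $(b_k)$. For each $n$, let $\mathcal L$ be a finite family of $\Gamma$-invariant probability densities with respect to $Q$ such that
\[
 \bigl\|\max_{L\in\mathcal L}|L^{=k}|\bigr\|\le4^{-k}\qquad\text{for all }k\ge1.
\]
Suppose that for each $L\in\mathcal L$ there are integers $y_k(L)\in[0,b_k]$ and reals $\theta_k(L)\in[1/b_k,b_k]$ with the following property. For each fixed $K$ and uniformly in $L$, the law of $(X_k)_{k\le K}$ under $L\,dQ$ is within $o(1)$ in total variation of that of independent variables $y_k(L)+\Po(\theta_k(L))$. Then for every $\eps>0$ there are $\delta>0$ and $K_0$ such that, for large $n$, with $Q$-probability at least $1-\eps$,
\[
 L\ge\delta\qquad\text{for every $L\in\mathcal L$ with $y_k(L)\le X_k$ for all $k\le K_0$.}
\]
\end{lemma}

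\begin{proof}
Let $\cE$ be the event that no connected subgraph with at most $\omega$ edges has more edges than vertices. We let $\omega\to\infty$ so slowly that $Q(\cE)\to1$.

We first claim that, for fixed $K$ and large $n$, every $\Gamma$-invariant $f\in V_K$ agrees on $\cE$ with a function of $X_1,\dots,X_K$. This is clear for $K=0$. For $K\ge1$, averaging over $\Gamma$ lets us write $f=\sum_{x\in\Omega_K}u(x)\ind_{S(x)}$ with $u$ invariant. Take $\widetilde u$ from Lemma~\ref{lem:leaves}. By \eqref{eq:partner}, the invariant function $\sum_x(u-\widetilde u)(x)\ind_{S(x)}$ lies in $V_{K-1}$, and the claim holds for it by induction. The function $\sum_x\widetilde u(x)\ind_{S(x)}$ is a linear combination of counts of multigraphs with $K$ edges and minimum degree at least two. On $\cE$, such a count is zero unless the multigraph is a disjoint union of cycles. If it has $t_j$ cycles of length $j$, then the count is $\prod_j\binom{X_j}{t_j}$. This proves the claim.

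Let $\cG_K$ be the $\sigma$-field generated by $\cE$ and $X_1,\dots,X_K$, and let $L_K=\ind_\cE\,\EE_Q[L\mid\cG_K]$. The function $R_K=\max_L|L-L^{\le K}|$ has norm at most $4^{-K}/3$. By the claim, $\ind_\cE L^{\le K}$ is $\cG_K$-measurable, so $|\ind_\cE L-L_K|\le R_K+\EE_Q[R_K\mid\cG_K]$. Hence
\begin{equation}\label{eq:approx}
 \bigl\|\max_{L\in\mathcal L}|\ind_\cE L-L_K|\bigr\|\le4^{-K}.
\end{equation}
Define
\[
 w_{L,k}(x)=\frac{\PP\bigl(y_k(L)+\Po(\theta_k(L))=x\bigr)}{\PP(Z_k=x)} .
\]
Since $\|L\|\le2$, the event $\cE$ also has probability $1-o(1)$ under $L\,dQ$. So, for fixed $x_1,\dots,x_K$ and uniformly in $L$,
\begin{equation}\label{eq:product}
 L_K=\prod_{k\le K}w_{L,k}(x_k)+o(1)\qquad\text{on }\cE\cap\{X_k=x_k\text{ for all }k\le K\}.
\end{equation}
By \eqref{eq:approx}, we have $\EE_Q|L_k-L_{k-1}|\le5\cdot4^{-k}$. The variables $w_{L,j}(Z_j)$ are independent with mean one, and the laws defining them are uniformly tight. Therefore \eqref{eq:product} gives, for fixed $k$, large $n$ and all $L$,
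\[
 \EE|w_{L,k}(Z_k)-1|=\EE\Bigl|\prod_{j\le k}w_{L,j}(Z_j)-\prod_{j<k}w_{L,j}(Z_j)\Bigr|\le6\cdot4^{-k}.
\]
By Markov's inequality, the set $I_{L,k}=\{x:w_{L,k}(x)\ge1-2^{-k}\}$ contains $Z_k$ with probability at least $1-6\cdot2^{-k}$. Now $w_{L,k}(x)$ is proportional to $(x)_{y_k(L)}(\theta_k(L)/\lambda_k)^x$, which is unimodal in $x$. So $I_{L,k}$ is an interval of integers, and it must contain the finite set
\[
 J_k=\bigl\{x:\PP(Z_k\le x)>6\cdot2^{-k}\text{ and }\PP(Z_k\ge x)>6\cdot2^{-k}\bigr\}.
\]
This set does not depend on $L$, and $\PP(Z_k\notin J_k)\le12\cdot2^{-k}$.

Choose $K_0\ge1$ with $12\cdot2^{-K_0}\le\eps/4$, and then $M$ with $\PP(\max_{k\le K_0}Z_k>M)\le\eps/4$. By the bounds on $y_k$ and $\theta_k$, there is $\delta>0$ such that $\prod_{k\le K_0}w_{L,k}(x_k)\ge5\delta$ whenever $y_k(L)\le x_k\le M$ for all $k\le K_0$. Finally, choose $K>K_0$ with $4^{-K}\le\eps\delta/4$. For large $n$, with probability at least $1-\eps$, all of the following hold: $\cE$ occurs, $X_k\le M$ for $k\le K_0$, $X_k\in J_k$ for $K_0<k\le K$, and $\max_L|L-L_K|\le\delta$. On this event, by \eqref{eq:product}, every $L$ as in the statement satisfies
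\[
 L\ge5\delta\prod_{k>K_0}(1-2^{-k})-o(1)-\delta\ge\delta. \qedhere
\]
\end{proof}

The statement on universality at fixed degree is now immediate.

\begin{proof}[Proof of Theorem~\ref{thm:universal}(b)]
Let $d\ge16C_0D^3$. Every $H\in\cH(n,D,d)$ satisfies $c_k(H)\le n^k(D/n)^k=D^k$. By Theorem~\ref{thm:levels}(b) and Lemma~\ref{lem:poisson}, we may apply Lemma~\ref{lem:conditioning} to the family of all $L_H$, with $y_k=c_k(H)$. As $\eps$ is arbitrary and $g\to\infty$, with $Q$-probability $1-o(1)$ we have $L_H>0$ for every $H$ such that $c_k(H)\le X_k$ for all $k\le g$. This remains true after conditioning on the pairing being simple.
\end{proof}

We next prove the sprinkling theorem. Let $\nu_d=\mu_1\oplus\dots\oplus\mu_1$, with $d$ terms. For even $n$, we use the following known results.
\begin{itemize}
\setlength\itemsep{0.3em}
\item[(F1)] For fixed $d\ge3$, the laws $\mu_d$ and $\nu_d$ are mutually contiguous \cite{Jan95,MRRW}.
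\item[(F2)] If $\omega(1)=d\le n^{1/10}$, then $\dtv(\mu_d,\nu_d)=o(1)$ \cite[Theorem 1.2]{Por}.
\item[(F3)] Fix $s$. If $\eta$ is an invariant law on $s$-regular graphs which is contiguous with respect to $\nu_s$, then $\lim_{k\to\infty}\limsup_{n\to\infty}\dtv(\eta\oplus\nu_{(k-1)s},\nu_{ks})=0$ \cite[Lemma 3.1]{Por}.
\item[(F4)] If $\eta,\eta'$ are laws on $s$-regular graphs and $(s+t)^3\le n$, then $\dtv(\eta\oplus\nu_t,\eta'\oplus\nu_t)=O(\dtv(\eta,\eta'))$, with an absolute constant \cite[Corollary 2.9(a)]{HLMPW}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:sprinkling}]
Let $H\sim\alpha$. The spread condition for one edge gives $r\le D$. Fix $d\ge16C_0D^2$, and let $P$ be the law of the planted pairing. Theorem~\ref{thm:levels}(a) gives $\|L_H^{=k}\|\le4^{-k}$. In particular $\|L_H\|\le2$, so $P$ is contiguous with respect to $Q$.

Since $\EE c_k(H)\le D^k$, for every $M\ge1$ we have $c_k(H)\le M(2D)^k$ for all $k$ with probability at least $1-1/(4M)$. We may thus apply Lemma~\ref{lem:poisson} conditionally on $H$. It shows that the planted pairing is simple with probability bounded away from zero. Conditioned on being simple, its graph has law $\alpha\oplus\mu_{d-r}$. This proves the first assertion of (a).

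An $r$-regular graph with $O(1)$ cycles of each bounded length has $nr(r-1)^{t-1}+O(1)$ directed paths of each fixed length $t\ge1$. So $\theta_k(H)$ converges in probability to a positive constant that depends only on $k$, $r$ and $d$. Under the additional assumption of (a), the $X_k$ therefore converge under $P$ to independent Poisson variables with positive means. We apply Lemma~\ref{lem:conditioning} to $\mathcal L=\{L_H\}$, with $y_k=0$. For every $\eps>0$, it gives $\delta>0$ such that $Q(A)\le\eps+P(A)/\delta$ for all events $A$ and large $n$. Thus $Q$ is contiguous with respect to $P$, and conditioning on simplicity completes the proof of (a).

For (b), fix $s\ge16C_0D^2$. By the above, independent samples of $\alpha$ and $\mu_{s-r}$ are edge-disjoint with probability bounded away from zero. By (F1), it follows that $\alpha\oplus\nu_{s-r}$ and $\alpha\oplus\mu_{s-r}$ are mutually contiguous. By (a) and (F1), the law $\eta=\alpha\oplus\nu_{s-r}$ is then contiguous with respect to $\nu_s$. Now (F3) and (F4) give $\dtv(\alpha\oplus\nu_{d-r},\nu_d)=o(1)$. In view of (F2), it remains to compare $\alpha\oplus\nu_t$ with $\alpha\oplus\mu_t$, where $t=d-r$.

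Let $G$ have law $\mu_t$ or $\nu_t$. For every graph $X$ of maximum degree at most $2r$, the graph $G$ shares no edge with $X$ with probability $\exp(-te(X)/n+o(1))$. This follows from \eqref{eq:mckay}, applied once for $\mu_t$ and $t$ times for $\nu_t$. Let $\gamma(G)$ be the probability that $H$ shares no edge with $G$, and let $H'$ be an independent copy of $H$. Then
\[
 \EE\gamma=(1+o(1))\ee^{-tr/2},\qquad\EE\gamma^2=(1+o(1))\ee^{-tr}\,\EE\,\ee^{te(H\cap H')/n}.
\]
Expanding over the subgraphs of $H'$ and using the spread condition, the last expectation is at most $(1+(\ee^{t/n}-1)D/n)^{rn/2}=1+o(1)$. So $\gamma/\EE\gamma\to1$ in $L^1$ under both laws. Hence conditioning on edge-disjointness changes the law of $G$ by $o(1)$ in total variation. Given $G$, the conditional law of $H$ is the same in both models. Therefore $\dtv(\alpha\oplus\mu_t,\alpha\oplus\nu_t)\le\dtv(\mu_t,\nu_t)+o(1)=o(1)$ by (F2).
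\end{proof}

\section{The binomial random graph and examples of spread graphs}

In the \emph{$k$-out graph}, each vertex independently chooses a uniformly random set of $k$ other vertices and is joined to all of them. Frieze \cite{Fri} proved that the $2$-out graph on an even number of vertices has a perfect matching with high probability. Applying this to the points, rather than to the vertices, places the pairing model inside $G(n,p)$.

\begin{lemma}\label{lem:kout}
For every $\eps\in(0,1)$ there is $B_\eps$ such that, if $p\le1$ and $np\ge(1+\eps)\log n+B_\eps d$, then $\pi\sim Q$ and $G\sim G(n,p)$ can be coupled so that $\PP(G(\pi)\subseteq G)=1-o(1)$, uniformly in $d$ and $p$.
\end{lemma}

\begin{proof}
Take a $2$-out graph on $\Omega$. Let $\pi$ be a uniformly random perfect matching of this graph if there is one, and a uniform pairing otherwise. By symmetry, $\pi\sim Q$. For $v\in[n]$, consider the set of other vertices containing a point chosen by a point of $v$. These sets are independent, have size at most $k=2d$, and have laws invariant under permutations of $[n]\setminus\{v\}$. So they can be extended to independent uniform $k$-sets. It therefore suffices to couple the $k$-out graph on $[n]$ inside $G(n,p)$.

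Let $\eta=\eps/8$, $b=4\log(1/\eta)$ and $B_\eps=6b$, and set
\[
 p_0=\frac{\eta\log n+bk}{n},\qquad p_1=\frac{(1+4\eta)\log n+bk}{n}.
\]
Then $2p_0+p_1\le p$. We use that a binomial variable $Y$ satisfies
\begin{equation}\label{eq:lower-tail}
 \PP(Y<k)\le\eta^{-k}\EE\,\eta^Y\le\eta^{-k}\ee^{-(1-\eta)\EE Y}.
\end{equation}

In a first round, include each arc on $[n]$ independently with probability $p_0$, and let $A$ be the set of vertices of out-degree less than $k$. By \eqref{eq:lower-tail} and Markov's inequality, $|A|\le\eta n$ with high probability. Each vertex outside $A$ chooses $k$ of its out-neighbours at random. Given $A$, these choices are independent uniform $k$-sets.

Suppose that $|A|\le\eta n$. In a second round, for each $u\in A$, include the arc $uv$ with probability $p_1$ if $v\notin A$, and with probability $p_1/2$ if $v\in A\setminus\{u\}$. We couple these arcs with a uniform $k$-set $S_u\subseteq[n]\setminus\{u\}$, independently for different $u$. Reveal one at a time which elements of $A\setminus\{u\}$ belong to $S_u$. Each does so with conditional probability at most $k/(n-|A|)\le p_1/2$, so we can ensure that $S_u\cap A$ consists of out-neighbours of $u$. Next, take $S_u\setminus A$ and the out-neighbourhood of $u$ outside $A$ to be initial segments of one random ordering of $[n]\setminus A$. Then $S_u$ consists of out-neighbours of $u$, unless $u$ has fewer than $k$ out-neighbours outside $A$. By \eqref{eq:lower-tail}, this exception has probability at most
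\[
 \eta^{-k}\exp\bigl(-(1-\eta)^2((1+4\eta)\log n+bk)\bigr)\le n^{-1-\eta}.
\]
So with high probability the two rounds together contain a $k$-out graph. After forgetting orientations, the first round is dominated by $G(n,2p_0)$, and conditionally on it the second is dominated by $G(n,p_1)$. Their union is therefore dominated by $G(n,p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:binomial}]
Let $j=2$ for (a) and $j=3$ for (b). Let $d$ be the least even integer with
\[
 d\ge\frac{\eps\log n}{2B_{\eps/2}}+MD^j,
\]
where $M=M(\eps)\ge1$ is large enough to make the failure probabilities in Corollary~\ref{cor:pairing} at most $\eps/2$. If $C_\eps$ is large, then Lemma~\ref{lem:kout} applies with $\eps/2$ in place of $\eps$. A $D$-spread random graph has a vertex of degree at least $d$ with probability at most
\[
 n\binom nd\Bigl(\frac Dn\Bigr)^d\le n\Bigl(\frac{\ee}{\sqrt d}\Bigr)^d=o(1),
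\]
because $d\ge D^2$ and $d=\Omega(\log n)$. In (a), we replace $H$ by the empty graph on this event. In (b), the same bound shows that every $D$-spread graph belongs to $\cH(n,D,d)$ when $n$ is large. Both statements now follow from Corollary~\ref{cor:pairing} and Lemma~\ref{lem:kout}.
\end{proof}

It remains to verify the spread condition for the graphs mentioned in the introduction. Counts of this kind are standard in applications of \cite{FKNP}.

\begin{lemma}\label{lem:examples}
Let $H$ be a graph on $[n]$ of maximum degree at most $\Delta$, where $\Delta\ge1$.
\begin{enumerate}
\item[(a)] If every subgraph of $H$ has at least one copy in expectation in $G(n,D/n)$, then $H$ is $110\Delta D$-spread.
\item[(b)] If $H$ is planar and has girth at least $c\log n$, then $H$ is $\ee^{2+2/c}\Delta$-spread.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ have $s$ edges and $v\le2s$ vertices, none of them isolated. The probability that a random relabelling of $H$ contains a given copy of $F$ is the number of embeddings of $F$ in $H$ divided by $(n)_v$, and $(n)_v\ge n^v\ee^{-2s}$. So $H$ is $\ee^2D'$-spread provided that every such $F$ has at most $n^v(D'/n)^s$ embeddings in $H$. This bound is multiplicative over components, so it suffices to prove it when $F$ is connected and has a copy in $H$.

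For (a), let $t$ be the largest number of vertex-disjoint copies of $F$ in $H$. The hypothesis for their union gives $t!\aut(F)^t\le(n^v(D/n)^s)^t$, and so $t\aut(F)\le\ee n^v(D/n)^s$. Every copy of $F$ meets one of these $t$ copies, and each vertex lies in at most $(\ee\Delta)^s$ connected subgraphs with $s$ edges (see, for example, \cite{KNP}). As $v\le2^s$, the number of embeddings is at most
\[
 \aut(F)\,tv(\ee\Delta)^s\le n^v(2\ee^2\Delta D/n)^s .
\]
Since $2\ee^4<110$, this proves (a).

For (b), Euler's formula gives $s-v+1\le2s/(c\log n)$. By following a spanning tree of $F$, we see that the number of embeddings is at most
\[
 n\Delta^s=n^{v}(\Delta/n)^sn^{s-v+1}\le n^v(\ee^{2/c}\Delta/n)^s. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planar}]
By Lemma~\ref{lem:examples}(b), all graphs in question are $D$-spread for a constant $D=D(\Delta,c)\ge\Delta$. They have no cycles of length at most $g=\frac c2\log n$, so Theorem~\ref{thm:universal}(b) gives the statement for $G(n,d)$ with $d\ge CD^3$. The statement for the binomial random graph follows by applying Theorem~\ref{thm:binomial}(b) with an arbitrarily small $\eps'<\eps$.
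\end{proof}

\end{document}
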